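\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Ot}{\widetilde{O}^+}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{A sharp bound for the Hodge numbers of Fano 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a quasismooth Fano 3-fold with a K3 elephant has
$h^{2,1}\le 240$, whatever its codimension, index or Picard rank.
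Equality holds only for deformations of $X_{42}\subset\PP(1,1,6,14,21)$.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the largest value of $h^{2,1}$ among all Fano
3-folds that have a K3 elephant. Brown and Fatighenti \cite{BF} computed
this number for the known families of index~1 in codimension at most~3.
The largest entry in their tables is $240$, for the hypersurface
$X_{42}\subset\PP(1,1,6,14,21)$. We show that no other family with a K3
elephant, known or unknown, reaches it.

As in \cite{BF}, a {\em Fano 3-fold} means a complex projective 3-fold $X$
with terminal cyclic quotient singularities and $-K_X$ ample. Its
cohomology carries a pure Hodge structure \cite{St}, and the only Hodge
numbers that vary are $h^{1,1}=h^{2,2}$ and $h^{2,1}=h^{1,2}$.
A {\em K3 elephant} is a surface $E\in|{-}K_X|$ with Du Val singularities.

Fano 3-folds form finitely many families \cite{KMMT}, but they are far from
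classified. In the smooth case the classification gives $h^{2,1}\le52$.
In the singular case a quasismooth K3 elephant bounds $h^{1,1}$, by the
Lefschetz theorem, but we know of no explicit bound on $h^{2,1}$ in the
literature.

\begin{thm}\label{th!main}
Let $X$ be a Fano 3-fold with a K3 elephant $E$.
\begin{enumerate}
\item\label{main1}
$h^{2,1}(X)\le240$, and so the Euler characteristic satisfies $e(X)\ge-476$.
\item\label{main2}
If $E$ is quasismooth, then the pair $(X,E)$ has at most $250$ moduli and
$b_3(X\setminus E)\le492$. Both bounds are attained by $X_{42}$.
\item\label{main3}
If $h^{2,1}(X)>231$, then a deformation of $X$ is birational to a
hypersurface of degree $42$ in $\PP(1,1,6,14,21)$. Moreover
$h^{2,1}(X)=240$ if and only if $X$ is deformation equivalent to a
quasismooth $X_{42}\subset\PP(1,1,6,14,21)$.
\end{enumerate}
\end{thm}

By a theorem of Sano (see \S\ref{s!def}), parts \eqref{main1} and
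\eqref{main3} hold as soon as $|{-}K_X|$ has a member with isolated
singularities. Our method gives nothing when $|{-}K_X|$ is empty.

The proof has two ingredients. The first is a K3 fibration, which exists
even when the elephant does not move.

\begin{thm}\label{th!fib}
Let $X$ be a Fano 3-fold with a K3 elephant $E$, and let $m$ be the least
integer with $h^0(X,-mK_X)\ge2$. Then $X$ is birational to a terminal
3-fold $Z$ with a K3 fibration $f\colon Z\to\PP^1$, such that the
birational transform $E_Z$ of $E$ satisfies $K_Z+E_Z\sim0$ and
$f^*(\infty)=mE_Z$.
\end{thm}

The second is a count of moduli. The number $h^{2,1}(X)$ counts the
deformations of $X$ that fix~$E$. We show that these are detected by the
motion of the critical values of $f$, and that the motion is constrained to
be isotropic for a quadratic form. A Borcherds product then bounds the number
of critical values.

K3 fibrations on general members of the 95 hypersurface families were found
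by Ryder \cite{Ry} and Cheltsov--Park \cite{CP1}. Our construction uses
Alexeev's minimal model program for mobile systems \cite{Al}, and a reduction
of the basket in the spirit of Chen--Chen \cite{CC}. Counting singular K3
fibres by modular forms goes back to \cite{BKPS,JT,MP}, and choosing the form
through a lattice with few roots is the method of \cite{GHS}. For the
calculation of Hodge numbers from monodromy, see \cite{DHT}.
The analogous question for Calabi--Yau 3-folds is whether $h^{2,1}\le491$,
a value attained by a double cover of $X_{42}$. Taylor \cite{Ta} gives
a physical argument for this in the elliptic case, and Xu \cite{Xu} proves
that some bound exists in general.

Theorem~\ref{th!fib} is proved in \S\ref{s!fib}, the count of moduli is made
in \S\ref{s!moduli}, and Theorem~\ref{th!main} follows in \S\ref{s!bounds}.

\section{Preliminaries}

\subsection{Deformations of a Fano 3-fold and its elephant}\label{s!def}

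Throughout, $U=X\setminus E$ and $\Omega$ is a rational 3-form on $X$ with
divisor $-E$. The variety $U$ is affine. It is also smooth, since $K_X$ is
not Cartier at any singular point of $X$. The pair $(X,E)$ is plt by
inversion of adjunction, and its discrepancy along a divisor $G$ over $X$ is
the integer $\ord_G\Omega$. Therefore
\begin{equation}\label{eq!ord}
\ord_G\Omega\ge0\quad\text{for every divisor $G\ne E$ over $X$.}
\end{equation}
We call $E$ {\em quasismooth} if the pair is everywhere locally isomorphic
to $(x_1=0)\subset\frac1r(1,a,r-a)$ for some $r\ge1$.

\begin{thm*}[Sano {\cite[Theorem~1.3]{Sa}}]
Let $X$ be a terminal projective 3-fold with $-K_X$ ample, and let
$E\in|{-}K_X|$ have isolated singularities. Then $(X,E)$ has a small
deformation which is a Fano 3-fold with a quasismooth K3 elephant.
\end{thm*}

Terminal quotient singularities are rigid, so the Hodge numbers of a Fano
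3-fold do not change under deformation. In proving Theorem~\ref{th!main} we
may therefore assume that $E$ is quasismooth. Write
$\mu=h^1(X,T_X(-\log E))$ for the number of moduli of the pair. The Gysin
sequence is
\begin{equation}\label{eq!gysin}
0\to H^3(X)\to H^3(U)\xrightarrow{\ \Res\ }H^2(E)\to H^4(X)\to0,
\end{equation}
and it identifies $H^3(X)$ with the weight~3 part $W_3H^3(U)$.
The next lemma is standard; compare \cite{Be} and \cite[Theorem~1]{BF}.

\begin{lemma}\label{lem!torelli}
Suppose $E$ is quasismooth. Deformations of $(X,E)$ are unobstructed. On a
versal family of triples $(X,E,\Omega)$, the Gauss--Manin derivative
$v\mapsto\nabla_v[\Omega]$ maps the tangent space onto $F^2H^3(U)$, which
has dimension $\mu+1$. Moreover
\begin{equation}\label{eq!mu}
\mu\le h^{2,1}(X)+19\quad\text{and}\quad b_3(U)=h^{2,1}(X)+\mu+2.
\end{equation}
\end{lemma}

\begin{proof}
Contraction with $\Omega$ identifies $T_X(-\log E)$ with the reflexive sheaf
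$\Omega^2_X(\log E)$. Thus
$H^i(T_X(-\log E))\cong\operatorname{Gr}_F^2H^{2+i}(U)$ by \cite{St}.
This vanishes for $i=2$ because $U$ is affine. For $i=1$ the isomorphism
sends the Kodaira--Spencer class of $v$ to $\nabla_v[\Omega]$ modulo
$F^3=\C[\Omega]$. Finally \eqref{eq!gysin} gives
$\mu=h^{2,1}(X)+h^{1,1}(E)-h^{2,2}(X)$, and both formulas follow.
\end{proof}

\subsection{Modular forms}\label{s!forms}

Let $T$ be an even lattice of signature $(2,n)$. A {\em root} is a vector of
square $-2$. Let $\cD$ be one of the two components of
\[
\{\omega\in T_\C \mid (\omega,\omega)=0,\ \|\omega\|^2:=(\omega,\bar\omega)>0\}.
\]
Write $O^+(T)$ for the group of isometries preserving $\cD$, and $\Ot(T)$ for
the normal subgroup that acts trivially on $T^*/T$. We view a modular form
of weight $k$ as a holomorphic function on $\cD$, homogeneous of degree $-k$.
If $\Phi$ is a cusp form, then $|\Phi(\omega)|\,\|\omega\|^k$ is bounded.
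We write $\II_{p,q}$ for the even unimodular lattice of signature $(p,q)$.

\begin{thm}[{\cite{Bo,BKPS}, \cite[Theorem~8.2, Corollary~8.12]{GHS}}]\label{th!borch}
Suppose $T$ is a primitive sublattice of $\II_{2,26}$ whose orthogonal
complement has $R>0$ roots. Then there is a cusp form $\Phi$ of weight
$12+R/2$ and character $\det$ for $\Ot(T)$, all of whose zeros lie on
hyperplanes $x^\perp$ with $0\ne x\in T$.
\end{thm}

Here $\Phi$ is the quasi-pullback of the Borcherds form $\Phi_{12}$. The
construction also applies when $n=0$, where boundedness is automatic. The
reflection in a root $\delta\in T$ lies in $\Ot(T)$ and has determinant
$-1$, so $\Phi$ vanishes on $\delta^\perp$.

\begin{thm}[Brieskorn, Looijenga \cite{Lo}; see \cite{HU}]\label{th!looij}
Let $T=\II_{2,10}$. The ring of modular forms for $O^+(T)$ is freely generated
by forms $\phi_k$ of weights
\[
k=4,\,10,\,12,\,16,\,18,\,22,\,24,\,28,\,30,\,36,\,42,
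\]
which embed $\cD/O^+(T)$ as an open subset of $\C^{11}$. They can be chosen so
that the $\II_{1,9}$-polarised K3 surface with period vector $\omega$ is
birational to
\begin{equation}\label{eq!k3}
w^2=y^3+z^7+\sum_{i=0}^4\phi_{28-6i}(\omega)\,z^iy+\sum_{i=0}^5\phi_{42-6i}(\omega)\,z^i,
\end{equation}
with its 2-form equal to $dy\wedge dz/w$.
\end{thm}

These eleven weights add up to $242$.

\subsection{An overview of the proof}

Take $(X,E)$ very general in its family, and let $f$ be the fibration of
Theorem~\ref{th!fib}. To each critical value $s\ne\infty$ we attach three
numbers: its contribution $w_s\in\{0,\frac12,1\}$ to the moduli, the rank
$r_s$ of $M_s-1$, where $M_s$ is the local monodromy, and the order of
vanishing $\nu_s$ of a cusp form of weight $k$. We prove that
\[
\sum r_s\le2h^{2,1}(X)+42,\qquad h^{2,1}(X)+2\le\sum w_s,\qquad
\sum\nu_s\le k,\qquad 3w_s\le r_s+\nu_s .
\]
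Together these give $h^{2,1}(X)\le k+36$. Appendix~\ref{app!roots} shows that
we can take $k\le195$, unless the transcendental lattice of the fibres is
$\II_{2,10}$. In that case Theorem~\ref{th!looij} gives
$h^{2,1}(X)+2\le242$.

\section{Fano 3-folds and K3 fibrations}\label{s!fib}

\subsection{Models}\label{s!models}

A {\em model} of $(X,E)$ is a normal projective $\Q$-factorial 3-fold $Y$ with
a birational map $X\dashrightarrow Y$ such that
\begin{enumerate}
\item[(a)] the map is an open embedding outside finitely many points and
rational curves of $E$;
\item[(b)] the divisor of $\Omega$ on $Y$ is $-E_Y$, where $E_Y$ is the
birational transform of $E$.
\end{enumerate}
We prove Theorem~\ref{th!fib} with $Z$ a model. In particular $U$ will be an
open subset of $Z$.

By \eqref{eq!ord} the pair $(Y,E_Y)$ is plt, and an exceptional divisor $G$
over $Y$ has discrepancy
\begin{equation}\label{eq!disc}
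a(G,Y)=\ord_G\Omega+\ord_GE_Y,
\end{equation}
a sum of two nonnegative terms. So $Y$ is canonical. By
\cite[Corollary~1.4.3]{BCHM} we may extract any finite set of exceptional
divisors with $\ord_G\Omega=0$. The result is $\Q$-factorial, satisfies (b),
and is isomorphic to $Y$ away from the centres of these divisors. In
particular the terminalisation of a model is a model, because it does not
change the smooth locus.

\begin{lemma}\label{lem!rational}
If $E$ is quasismooth and $Y$ is a model, then every prime divisor
$G\ne E_Y$ in $Y\setminus U$ is rational.
\end{lemma}

\begin{proof}
Resolve $X$ by successive Kawamata blowups. This gives a smooth 3-fold $X'$
with rational exceptional divisors, on which $\dv\Omega=-E'$ with $E'$ smooth.
Suppose $G$ is not a divisor on $X'$. As $\ord_G\Omega=0$, its centre is a
curve $C\subset E'$. Blowing up the generic point of $C$ reproduces the same
situation, so $G$ is reached by blowing up $C\subset E'$ repeatedly. Thus $G$
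is birational to $C\times\PP^1$. Either $C$ is exceptional over $E$, or
$X\dashrightarrow Y$ is not an open embedding along its image. In both cases
$C$ is rational.
\end{proof}

Let $V\subset H^0(X,mE)$ be a space of rational functions with $1\in V$ and
$\dim V\ge2$. The divisors $\dv\varphi+mE$, for $\varphi\in V$, form a linear
system $\cM$. It is mobile: one member is $mE$, and by the minimality of $m$
no other member contains $E$. For $G$ exceptional over $X$,
\[
a\bigl(G,X,\tfrac1m\cM\bigr)=\ord_G\Omega-\tfrac1m\min_{\varphi\in V}\ord_G\varphi\ \ge0 .
\]
We say that $G$ is {\em $V$-crepant} if equality holds, that is, if
$\ord_G\Omega=0$ and no $\varphi\in V$ has a pole along $G$. There are only
finitely many such $G$, since they all appear on any resolution on which
$\cM$ becomes free. If $Y$ is a model with $V\subset H^0(Y,mE_Y)$, then every
divisor of $Y$ that is exceptional over $X$ is $V$-crepant. In that case $V$
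defines a mobile system $\cM_Y$, and the same formula gives the discrepancies
of $(Y,\frac1m\cM_Y)$.

\subsection{The case $m=1$}

Since $H^1(\cO_X)=0$, the system $|E|$ cuts out on $E$ a complete, nonempty
linear system of Weil divisors. Every effective divisor on a projective K3
surface is linearly equivalent to a sum of rational curves
(Bogomolov--Mumford; see \cite{LL}). Applying this on the minimal resolution
of $E$, we find a pencil $\cM\ni E$ whose base locus consists of rational
curves. Let $V$ be the corresponding space of functions.

Extract all the $V$-crepant divisors. Their centres lie in the base locus,
so we obtain a model $Z$, and the pair $(Z,\cM_Z)$ is terminal. Two members
of $\cM_Z$ that meet do so along a curve, and the blowup of that curve would
have discrepancy at most~$0$. So $\cM_Z$ is free. Its general member is a
smooth anticanonical surface, and is K3 because $H^1(\cO_Z)=H^2(\cO_Z)=0$.
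This proves Theorem~\ref{th!fib} for $m=1$.

\subsection{The case $m\ge2$}

Call a model $Y$ {\em admissible} if $H^1(Y,kE_Y)=0$ for $0\le k<m$ and the
subspace $V_Y=H^0(Y,mE_Y)$ of $H^0(X,mE)$ has dimension at least~2. For
example, $X$ is admissible. Among the spaces $V_Y$ choose one, $V$, of least
dimension. Among admissible models with $V_Y=V$ choose $Y$ with the largest
Picard rank. This is possible because there are finitely many $V$-crepant
divisors.

\begin{lemma}\label{lem!nef}
We may choose $Y$ so that $E_Y$ is semiample. Then $Y$ is terminal and has no
point of index greater than $m$. If $\dim V\ge3$, it has no point of index $m$.
\end{lemma}

\begin{proof}
For general $D\in\cM_Y$ and small $\varepsilon>0$, the pair
$(Y,\frac{1+\varepsilon}mD)$ is klt, with log canonical class
$\varepsilon E_Y$. Run its minimal model program. Since $\cM_Y$ is mobile,
every step is a flip $Y\to Y_0\leftarrow Y^+$. The flipping curves are
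rational and lie in $E_Y$, so $Y^+$ is a model. The divisor
$E_{Y^+}\sim-K_{Y^+}$ is ample over $Y_0$. Relative Kawamata--Viehweg
vanishing and the Leray spectral sequence give
\[
H^1(Y^+,kE_{Y^+})=H^1(Y_0,kE_{Y_0})\subset H^1(Y,kE_Y)\qquad(k\ge0).
\]
So $Y^+$ is admissible, with the same space $V$ and the same Picard rank.
We may thus assume that $E_Y$ is nef, and then it is semiample by log
abundance \cite{KeMM}. The terminalisation of $Y$ is admissible with the same
$V$, so $Y$ is terminal by maximality.

Let $P\in Y$ have index $r\ge m$. Then $P\in E_Y$, and by \cite{Ka} there is a
divisor $G$ over $P$ with discrepancy $1/r$. By \eqref{eq!disc},
$\ord_G\Omega=0$ and $\ord_GE_Y=1/r$. Extracting $G$ gives a model
$\pi\colon Y_1\to Y$. Since $-K_{Y_1}$ is $\pi$-ample,
$R^1\pi_*\cO(kE_{Y_1})=0$ for $k\ge0$.

The order along $G$ of a local section of $\cO(kE_Y)$ is an integer which is
at least $-k/r$. Hence $\pi_*\cO(kE_{Y_1})$ equals $\cO(kE_Y)$ for $k<r$, and
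equals $\mathfrak m_P\cO(rE_Y)$ for $k=r$. If $r>m$, or if $r=m$ and
$\dim V\ge3$, it follows that $Y_1$ is admissible and $V_{Y_1}\subset V$.
This contradicts the choice of $V$ and $Y$.
\end{proof}

\begin{lemma}\label{lem!kappa}
The divisor $E_Y$ has Iitaka dimension~$1$.
\end{lemma}

\begin{proof}
Suppose not. Then $E_Y$ is nef of numerical dimension at least~2, so
Kawamata--Viehweg vanishing gives $H^i(Y,kE_Y)=0$ for $i\ge2$ and $k\ge0$.
Therefore $\chi(kE_Y)=1$ for $0\le k<m$, and $\chi(mE_Y)\le\dim V$. By Reid's
Riemann--Roch formula \cite[\S10]{YPG}, the difference
$d(k)=\chi(kE_Y)-\chi((k-1)E_Y)$ is
\[
d(k)=2+\frac{k^2}2E_Y^3-\sum_{(b,r)}\frac{\overline{kb}\,(r-\overline{kb})}{2r}.
\]
The sum is over the basket of $Y$, with $b$ coprime to $r$, and the bar denotes
the least residue modulo~$r$. We have $d(k)=0$ for $0<k<m$, and every $r$ is
at most $m$.

We claim that every $r$ divides $m$, and that $r=m$ occurs. For $m=2$ this
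says only that the basket is nonempty, which follows from $d(1)=0$. So let
$m\ge3$. The finite Fourier expansion
\[
\frac{\overline j\,(r-\overline j)}{2r}
=\frac1r\sum_{\zeta^r=1,\ \zeta\ne1}\frac{1-\zeta^j}{|1-\zeta|^2}
\]
shows that
\begin{equation}\label{eq!fourier}
d(k)=2+\frac{k^2}2E_Y^3-\sum_\theta c_\theta(1-\cos k\theta)
\quad\text{with all } c_\theta>0.
\end{equation}
Here $\theta$ runs through the angles in $(0,\pi]$ with $e^{ir\theta}=1$ for
some $r$ in the basket. All of them are at least $\alpha=2\pi/m$. We use the
identities
\[
\sum_{k=1}^{m-1}\sin k\alpha=0,\qquad
\sum_{k=1}^{m-1}k^2\sin k\alpha=-\frac{m^2}2\cot\frac\alpha2,\qquad
\sum_{k=1}^{m-1}\sin k\alpha\cos k\theta
=\frac{\sin\alpha\,(1-\cos m\theta)}{2(\cos\theta-\cos\alpha)},
\]
where the last fraction is read as $0$ at $\theta=\alpha$. Multiplying
\eqref{eq!fourier} by $\sin k\alpha$ and summing gives
\[
0=\frac{m^2}4\cot\frac\alpha2\cdot E_Y^3
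+\sum_\theta c_\theta\,\frac{\sin\alpha\,(1-\cos m\theta)}{2(\cos\alpha-\cos\theta)} .
\]
Every term is nonnegative. So $E_Y^3=0$ and every $r$ divides $m$. Now $d$ has
period $m$ and takes the values $2,0,\dots,0$. Its Fourier coefficient at
$\alpha$ is therefore nonzero, so $r=m$ occurs. This proves the claim.

It follows that $Y$ has a point of index $m$, and that $d(m)\ge2$, whence
$\dim V\ge3$. This contradicts Lemma~\ref{lem!nef}.
\end{proof}

Put $Z=Y$. A multiple of $E_Z$ defines a fibration $f$ of $Z$ over a curve,
which is $\PP^1$ because $H^1(\cO_Z)=0$. The surface $E_Z$ is the support of a
fibre, which we place at $\infty$. Its multiplicity is the least $k$ with
$h^0(kE_Z)\ge2$, namely $m$. The general fibre $F$ is smooth with $K_F\sim0$.
The sequence
\[
0\to\cO_Z((m-1)E_Z)\to\cO_Z(mE_Z)\to\cO_{E_Z}\to0
\]
gives $H^1(Z,\cO_Z(F))=0$, since $E_Z$ is a K3 surface with Du Val
singularities. As $H^2(\cO_Z)=0$, we get $H^1(\cO_F)=0$. So $F$ is K3, and
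Theorem~\ref{th!fib} is proved.

\section{Moduli and singular fibres}\label{s!moduli}

\subsection{The periods of the fibres}\label{s!periods}

From now on $E$ is quasismooth. Take an algebraic versal family of triples
$(X,E,\Omega)$, and apply Theorem~\ref{th!fib} to its geometric generic fibre.
Spread out the result, and add two parameters for the choice of an affine
coordinate $t$ on $\PP^1\setminus\infty$. This gives a smooth connected variety
$B$, smooth over the versal base, that carries
\begin{itemize}
\item a family of terminal models $Z$ with K3 fibrations $f\colon Z\to\PP^1$;
\item resolutions $\Zh\to Z$ that are isomorphisms over the smooth locus;
\item a finite set $\Sigma$ of disjoint sections $t=s(b)$, the critical values
of $f$ in $\C$.
\end{itemize}
After shrinking $B$, all this is topologically locally trivial over $B$. We fix
a very general point $b\in B$ and replace $X$ by the fibre over it. Write
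$Z^\circ=f^{-1}(\C\setminus\Sigma)$.

Let $H=H^2(F,\Z)$ for a smooth fibre $F$. The class $\omega=\omega_t\in H_\C$ of
the 2-form $\Omega/dt$ on the fibre over $t$ is a multivalued holomorphic
function of $t$ and the point of $B$. Let $T\subset H$ be the smallest
primitive sublattice with all values of $\omega$ in $T_\C$. Since $b$ is very
general, $T$ is the transcendental lattice of the very general fibre of $f$.
It has signature $(2,n)$, the function $\omega$ takes values in $\cD$, and the
monodromy acts through $O^+(T)$.

For $s\in\Sigma$, let $M_s$ be the local monodromy on $H$, and set
\[
r_s=\rk(M_s-1),\qquad
w_s=\min\bigl\{1,\ \tfrac12\rk\bigl((M_s-1)|_T\bigr)\bigr\}.
\]
Put $\tau=t-s(b)$. The nilpotent orbit theorem \cite{Sch} gives, for $\tau$ small
and $b$ varying near our point,
\begin{equation}\label{eq!orbit}
\omega=\tau^{-\beta_s}\exp\Bigl(\frac{\log\tau}{2\pi i}N\Bigr)\,a(\tau^{1/e},b),
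\qquad
\|\omega\|^2\asymp|\tau|^{-2\beta_s}\bigl|\log|\tau|\bigr|^{j}.
\end{equation}
Here $\beta_s\in\Q$, $N$ is the logarithm of the unipotent part of $M_s|_T$, and
$a$ is holomorphic with $a(0,b)\ne0$. The integer $j\ge0$ vanishes exactly
when $N=0$, and in that case $a(0,b)\in\cD$.

\begin{lemma}\label{lem!local}
\begin{enumerate}
\item\label{loc1}
$0\le\beta_s<1$. If $w_s<1$, then $\beta_s=0$ and $N=0$.
\item\label{loc2}
Near $t=\infty$, the function $t\omega_t$ is holomorphic in $(t^{-1/e},b)$ for
some $e$. Its limit $\omega_\infty$ lies in $\cD$, and is the image of
$\Res[\Omega]$ under a map $H^2(E,\C)\to H_\C$ that is flat in~$b$.
\item\label{loc3}
If some $w_s$ equals $\frac12$, then $\sum_{s\in\Sigma}\beta_s<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $\Omega$ is holomorphic on $\Zh$ over $\C$, so $\|\omega_t\|^2$ is
locally integrable and $\beta_s<1$. At a general point of a component of
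$f^{-1}(s)$, the 3-fold $Z$ is smooth and $\Omega$ does not vanish. Integrating
over the part of the fibre near this point bounds $\|\omega_t\|$ from below, so
$\beta_s\ge0$.

If $w_s<1$, then $M_s|_T$ is the identity or a reflection, so $N=0$. The
isotropic vector $a(0,b)$ is an eigenvector with eigenvalue $e^{-2\pi i\beta_s}$.
A reflection has no isotropic eigenvector for the eigenvalue $-1$, so
$\beta_s=0$.

(2) Make the base change $t=u^{-m}$ and normalise. Near $E_Z$ this cover of $Z$
is \'etale in codimension~1. So its central fibre $\widetilde E$ is a reduced
plt boundary, and hence has Du Val singularities. Since
$\Omega=\frac{dt}t\wedge t\omega_t$, the form $t\omega_t$ generates the relative
dualising sheaf. Its restriction to $\widetilde E$ is a fixed multiple of the
pullback of $\Res\Omega$ by $\widetilde E\dashrightarrow E$. The statement now
follows by simultaneous resolution.

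(3) The function $-\log\|\omega\|^2$ is a potential for the invariant K\"ahler
metric on $\cD/\C^*$. Thus $\log\|\omega_t\|+\sum\beta_s\log|t-s|$ is
superharmonic on $\C\setminus\Sigma$. If $\sum\beta_s\ge1$, it is bounded below
by \eqref{eq!orbit} and part~(2), and so is constant. Then the period map of
$f$ is constant, $T$ is positive definite of rank~2, and $O^+(T)$ contains no
reflection.
\end{proof}

\subsection{A lower bound for $h^{2,1}$}

\begin{lemma}\label{lem!lower}
$\sum_{s\in\Sigma}r_s\le2h^{2,1}(X)+42$.
\end{lemma}

\begin{proof}
Regard $H_\Q$ as a local system on $\C\setminus\Sigma$, and let $\iota$ be the
inclusion into $\PP^1$. An ample class is invariant, so the Euler characteristic
formula gives
\[
\dim H^1(\PP^1,\iota_*H_\Q)\ \ge\ \sum_{s\in\Sigma}r_s-2\cdot21 .
\]
This group is a subspace of $H^1(\C\setminus\Sigma,H_\Q)=H^3(Z^\circ)$, and lies
in the image $I$ of $H^3(\Zh)$; see \cite[\S15]{Zu}.

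By \cite[8.2.8]{De}, a class in $H^3(\Zh)$ that vanishes on $Z^\circ\cap U$ is a
sum of Gysin images of classes in $H^1$ of resolutions of the divisors in the
complement. Those divisors that meet $Z^\circ$ are rational by
Lemma~\ref{lem!rational}. So the class already vanishes on $Z^\circ$, and $I$
injects into $H^3(Z^\circ\cap U)$. Its image there is a quotient of
$W_3H^3(U)=H^3(X)$. Hence $\dim I\le2h^{2,1}(X)$.
\end{proof}

\subsection{An upper bound for $h^{2,1}$}

For a tangent vector $v$ to $B$ at $b$, a dot denotes the derivative along $v$
with $t$ held fixed. Let $W$ be the vector space of all the resulting
multivalued functions $\dot\omega$ of $t$. Let $W_0\subset W$ be the subspace on
which $\dot\omega_\infty=0$, that is, on which $t\dot\omega\to0$ as $t\to\infty$.

\begin{lemma}\label{lem!W}
$\dim W\ge\mu+3$ and $\dim W_0\ge h^{2,1}(X)+2$.
\end{lemma}

\begin{proof}
We first show that $\dot\omega=0$ implies $\nabla_v[\Omega]=0$ in $H^3(U)$. Let
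$\widehat U\supset U$ be the part of $\Zh$ over $\C$, and let
$\Theta\subset\widehat U$ be the union of the fibres over $\Sigma$. In
$H^3(Z^\circ)=H^1(\C\setminus\Sigma,H_\C)$, the class $\nabla_v[\Omega]$ is
represented by $\dot\omega\,dt=0$. So on $\widehat U$ it is the restriction of a
class $\eta$ in the image $J$ of $H_3(\Theta)\to H^3(\Zh)$.

A holomorphic 3-form has zero integral over any 3-cycle in the surface $\Theta$.
This holds at every point of $B$, so differentiating shows that $\eta$ is
orthogonal to $J$. Since $H^1(\Zh)=0$, the cup product polarises $H^3(\Zh)$, and
so it is nondegenerate on the Hodge substructure $J$. Thus $\eta=0$.

By Lemma~\ref{lem!torelli}, we now have a well-defined surjection
$W\to F^2H^3(U)$ sending $\dot\omega$ to $\nabla_v[\Omega]$. The preimage of
$H^{2,1}(X)$ lies in $W_0$, by \eqref{eq!gysin} and
Lemma~\ref{lem!local}\eqref{loc2}. The kernel contains $\partial_t\omega$ and
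$\partial_t(t\omega)$, which come from translating and scaling $t$. These two
are independent. Otherwise $(c_0+c_1t)\,\omega_t$ would be constant for some
$(c_0,c_1)\ne0$, and $\omega_t$ would either be constant or have a simple pole
in $\C$. Lemma~\ref{lem!local} excludes both.
\end{proof}

\begin{lemma}\label{lem!upper}
$\dim W_0\le\sum_{s\in\Sigma}w_s$.
\end{lemma}

\begin{proof}
Let $\Sigma_1$ be the set of $s$ with $w_s=\frac12$, and $\Sigma_2$ the set with
$w_s=1$. Among tangent vectors with $\dot\omega_\infty=0$, let $A$ be the subspace
on which $\dot s=0$ for all $s\in\Sigma_2$. It has codimension at most
$|\Sigma_2|$. So it is enough to show that the image of $A$ in $W_0$ has
dimension at most $\frac12|\Sigma_1|$.

Take $v\in A$. The function $q(t)=(\dot\omega,\dot\omega)$ is single valued and
holomorphic on $\C\setminus\Sigma$. We examine it at each puncture.
\begin{itemize}
\item
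If $w_s=0$, then $\omega$ is holomorphic in $(t,b)$ across $t=s(b)$, so
$\dot\omega$ and $q$ are regular.
\item
If $s\in\Sigma_1$, then $M_s|_T$ is the reflection in a vector $\delta_s$. By
Lemma~\ref{lem!local}\eqref{loc1}, $\omega=a_0(\tau,b)+\tau^{1/2}c(\tau,b)\,\delta_s$,
where $a_0\perp\delta_s$ and both $a_0$ and $c$ are holomorphic. Put
$z_s=-\frac12c(0,b)\,\dot s$. Then $\dot\omega=z_s\tau^{-1/2}\delta_s+O(1)$, and $q$
has at most a simple pole, with residue $(\delta_s,\delta_s)z_s^2$.
\item
If $s\in\Sigma_2$, then $\dot s=0$, so $\dot\omega$ is given by \eqref{eq!orbit} with
$\dot a$ in place of $a$. Thus $q=\tau^{-2\beta_s}(\dot a,\dot a)$. It is regular if
$\beta_s<\frac12$, and has at most a simple pole otherwise.
\item
At infinity $t^2q\to0$, so $q=O(t^{-3})$.
\end{itemize}

Suppose $\Sigma_1\ne\emptyset$. By Lemma~\ref{lem!local}\eqref{loc3} there is at most
one $s_0$ with $\beta_{s_0}\ge\frac12$, and it lies in $\Sigma_2$. Set $p=t-s_0$ if
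there is one, and $p=1$ if not. The residue theorem for $pq\,dt$ gives
\[
\sum_{s\in\Sigma_1}p(s)\,(\delta_s,\delta_s)\,z_s^2=0 .
\]
The image of the linear map $z\colon A\to\C^{\Sigma_1}$ is therefore isotropic for
a nondegenerate quadratic form. So it has dimension at most $\frac12|\Sigma_1|$.
This also holds when $\Sigma_1$ is empty.

It remains to show that $z(v)=0$ implies $\dot\omega=0$. By the list above, the
ratio of the Hodge norms of $\dot\omega$ and $\omega$ then grows at most like a
power of $|\log|\tau||$ at each $s\in\Sigma$, and it tends to $0$ at infinity.
Modulo $\omega$, the vector $\dot\omega$ is a holomorphic section $\xi$ of the
pullback of the tangent bundle of $\cD/\C^*$. This bounded symmetric domain has
nonpositive bisectional curvature, so $\log\|\xi\|$ is subharmonic. By the
growth estimate it extends across $\Sigma$, and it tends to $-\infty$ at
infinity. Hence $\xi=0$. Now $\dot\omega=g(t)\,\omega$ for a single valued
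holomorphic function $g$. By the same estimate $g$ is entire and vanishes at
infinity, so $g=0$.
\end{proof}

\section{Explicit bounds}\label{s!bounds}

\subsection{Lattices other than $\II_{2,10}$}\label{s!general}

Let $\Phi$ be a cusp form of weight $k$ given by Theorem~\ref{th!borch}. Let $\gamma$
run through representatives of the $d$ cosets of $\Ot(T)$ in $O^+(T)$, and set
\[
P(t)=\prod_\gamma\Phi(\gamma\omega_t)^2 .
\]
This function is single valued. It is not identically zero, because for very
general $t$ no nonzero vector of $T$ is orthogonal to $\omega_t$. It is bounded by
a constant times $\|\omega_t\|^{-2dk}$, so by Lemma~\ref{lem!local} it is a
polynomial of degree at most $2dk$. The numbers $\nu_s=\frac1{2d}\ord_sP$ thus satisfy
\begin{equation}\label{eq!nu}
\nu_s\ge0\quad\text{and}\quad\sum_{s\in\Sigma}\nu_s\le k.
\end{equation}

\begin{lemma}\label{lem!ineq}
$3w_s\le r_s+\nu_s$ for every $s\in\Sigma$.
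\end{lemma}

\begin{proof}
We always have $r_s\ge2w_s$, and the inequality is clear if $w_s=0$ or
$r_s\ge2w_s+1$. So suppose $r_s=2w_s\in\{1,2\}$. It is enough to show that each
$\Phi(\gamma\omega_t)$ vanishes at $s$ to order at least $w_s$.

In this situation $M_s-1$ has the same rank on $T$ as on $H$, so $M_s$ is the
identity on $T^\perp$. As $H$ is unimodular, $M_s|_T$ lies in $\Ot(T)$. An isometry
$M$ has determinant $(-1)^{\rk(M-1)}$. So the bounded function
$\Phi(\gamma\omega_t)$ is multiplied by $(-1)^{r_s}$ on going around $s$. If
$r_s=1$, its order is therefore at least $\frac12$. If $r_s=2$, its order is an
integer, and we need only show that it tends to~$0$.

If $\|\omega_t\|\to\infty$, this holds because $\Phi$ is a cusp form. Otherwise
$\beta_s=0$ and $N=0$. Then $M_s$ has finite order, and $\omega_t$ tends to a point
$\omega_s\in\cD$ fixed by $M_s$. Let $L\subset T$ be the orthogonal complement in $H$
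of the invariants of $M_s$. It has rank~2, and is negative definite since it is
orthogonal to $\omega_s$. Unimodularity of $H$ gives $(1-M_s)L^*\subset L$, so
$\det L\le\det\bigl((1-M_s)|_L\bigr)\le4$. Hence $L$ is $A_2$ or $A_1\oplus A_1$, and
contains a root $\delta$. The form $\Phi$ vanishes on $(\gamma\delta)^\perp$, and so
at $\gamma\omega_s$.
\end{proof}

Suppose that $T\not\cong\II_{2,10}$. By Lemma~\ref{lem!roots} below we can take
$k\le12+183=195$. Lemmas~\ref{lem!lower}--\ref{lem!ineq} and \eqref{eq!nu} give
\[
3\bigl(h^{2,1}(X)+2\bigr)\le3\sum w_s\le\sum r_s+\sum\nu_s\le2h^{2,1}(X)+42+195 .
\]
Thus $h^{2,1}(X)\le231$, and $\mu\le250$ by \eqref{eq!mu}.

\subsection{The lattice $\II_{2,10}$}\label{s!unimod}

Now suppose that $T\cong\II_{2,10}$, and let $\phi_k$ be the eleven forms of
Theorem~\ref{th!looij}. The function $\varphi_k(t)=\phi_k(\omega_t)$ is single valued.
It is bounded near each $s\in\Sigma$ by \eqref{eq!orbit}, since $\beta_s\ge0$ and
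modular forms are holomorphic at the cusps. By Lemma~\ref{lem!local}\eqref{loc2} it
is a polynomial of degree at most $k$, and its coefficient of $t^k$ is
$\phi_k(\omega_\infty)$.

For very general $t$, no nonzero vector of $T$ is orthogonal to $\omega_t$, so the
stabiliser of $\omega_t$ in $O^+(T)$ is trivial. The $\phi_k$ are then local
coordinates on $\cD$ at $\omega_t$. Hence $\dot\omega\mapsto(\dot\varphi_k)$ is
injective on $W$, and on $W_0$ we have $\deg\dot\varphi_k<k$. With
Lemma~\ref{lem!W} this gives
\begin{equation}\label{eq!242}
h^{2,1}(X)+2\le\dim W_0\le\sum k=242,\qquad
\mu+3\le\dim W\le\sum(k+1)=253 .
\end{equation}

So in all cases $h^{2,1}(X)\le240$ and $\mu\le250$. It follows that
$e(X)=2+2h^{1,1}-2h^{2,1}\ge-476$, and that $b_3(U)\le492$ by \eqref{eq!mu}. A general
$X_{42}$ has $h^{1,1}=1$ and $h^{2,1}=240$ \cite[Table~1]{BF}. Its general elephant
has singularities $A_1$, $A_2$ and $A_6$, so $h^{1,1}(E)=11$, which gives $\mu=250$
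and $b_3(U)=492$. This proves parts \eqref{main1} and \eqref{main2} of
Theorem~\ref{th!main}.

\subsection{The extremal family}

Suppose $h^{2,1}(X)>231$, so that $T\cong\II_{2,10}$. Put $t=x_1/x_0$, and substitute
$x_0^k\varphi_k(x_1/x_0)$ for $\phi_k(\omega)$ in \eqref{eq!k3}. This defines a
hypersurface $X'$ of degree $42$ in $\PP(1,1,6,14,21)$, with coordinates
$x_0,x_1,z,y,w$.

For very general $t$, the fibres of $Z$ and $X'$ over $t$ are birational by a map
that matches their 2-forms. This map is unique. Indeed, an automorphism of the K3
fibre that preserves the 2-form is trivial on $T$. It is also trivial on
$T^\perp=\II_{1,9}$, whose Coxeter diagram has no symmetries. By uniqueness the map
between the geometric generic fibres is defined over $\C(t)$. So $X$ is birational
to $X'$.

Now let $h^{2,1}(X)=240$. Then $\dim W_0=242$ by \eqref{eq!242}. As $b$ varies, the
non-leading coefficients of the $\varphi_k$ therefore vary freely while the leading
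ones stay fixed. In particular we may take the coefficients of $x_0^{42}$ and
$x_0x_1^{41}$ to be general. The first makes $X'$ smooth on $x_0\ne0$. The second
makes it smooth on $x_0=0$, $x_1\ne0$, because the surface with period
$\omega_\infty$ has isolated singularities. Along $x_0=x_1=0$ it is quasismooth
because of the terms $w^2$, $y^3$ and $z^7$.

So $X'$ is a quasismooth member of family No.~88 of the 95. Cheltsov and Park
\cite[\S\S1.1--1.2]{CP2} prove that every such 3-fold is birationally superrigid,
by showing that $(X',\frac1l\cM)$ is canonical for each mobile system
$\cM\subset|{-}lK_{X'}|$. A minimal model program for $X$ therefore ends at $X'$.
Suppose that it contracts a divisor $G$. For small $\varepsilon>0$ and suitable $l$,
the system $|l(-K_X-\varepsilon G)|$ is very ample. Its transform is a mobile system
$\cM\subset|{-}lK_{X'}|$ with $a(G,X',\frac1l\cM)=-\varepsilon$, a contradiction.
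Thus $X$ has Picard rank~1, and $X\cong X'$. This completes the proof of
Theorem~\ref{th!main}.

\begin{remark}
The same coefficients give the moduli of $X_{42}$ directly. There are $253$ of
them, and $\mathrm{GL}_2$ acts on $x_0,x_1$. So $X_{42}$ has $249$ moduli, and the
choice of elephant adds one. (The 2017 preprint \cite{BF} lists $247$.)
\end{remark}

\appendix
\section{Lattices with few roots}\label{app!roots}

\begin{lemma}\label{lem!roots}
Let $T\not\cong\II_{2,10}$ be a primitive sublattice of $\II_{3,19}$ of signature
$(2,n)$. Then $T$ has a primitive embedding in $\II_{2,26}$ whose orthogonal
complement has at least $2$ and at most $366$ roots.
\end{lemma}

\begin{proof}
Put $l=25-n$ and $T'=T\oplus\Z\delta$, where $\delta$ is a root. The group $T^*/T$ is
generated by $20-n$ elements, so the discriminant group of $T'$ is generated by
$l-4$ elements. By \cite[Corollary~1.10.2]{Ni} there is an even negative definite
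lattice $\Lambda'$ of rank $l$ whose discriminant form is minus that of $T'$. Any
lattice in the genus of $\Lambda'$ can be glued to $T'$ to give $\II_{2,26}$. The
orthogonal complement $\Lambda$ of $T$ then has rank $l+1$ and contains $\delta$,
and $\Lambda'=\Lambda\cap\delta^\perp$.

Suppose $l\le14$. A simply laced root system of rank at most $15$ has at most $366$
roots, unless it is $D_{15}$. In that case $\Lambda=D_{15}$, since this lattice has no
proper even overlattice. We then replace $\Lambda$ by $E_8\oplus D_7$, which has the
same discriminant form and $324$ roots.

Suppose $l\ge15$. By Siegel's formula \cite{Si}, the weighted average number of
roots in the genus of $\Lambda'$ is
\[
\frac{c_l}{\sqrt\Delta}\prod_p\sigma_p,\qquad\text{where}\quad
c_l=\frac{(2\pi)^{l/2}}{\Gamma(l/2)},\quad \Delta=2|\det T|,
\]
and $\sigma_p$ is the local density at $p$. Let $u\ge4$ be the rank of the unimodular
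Jordan component of $\Lambda'\otimes\Z_p$. The density is a sum of normalised Gauss
sums, one for each reduced fraction $j/p^a$ modulo~1, and each has absolute value
at most $p^{-au/2}$. Hence
\[
\sigma_p\le\frac{1-p^{-u/2}}{1-p^{1-u/2}} .
\]
The product over the primes with $u\ge10$ is at most $\zeta(4)/\zeta(5)<1.044$.
We also have $c_{15}<518$, $c_l<482$ for $l\ge16$, and $c_{23}<167$.

If a prime has $u\le9$, then $p^6$ divides $\Delta$ and $\sigma_p\le\frac32$. In that
case the average is less than $518\cdot1.044\cdot\frac3{16}<102$. If there is no such
prime, the average is less than $1.044\,c_l/\sqrt\Delta$, and there are three cases.
\begin{itemize}
\item
If $l=15$, then $T$ has rank $12$ and is not unimodular. An even lattice of even
rank cannot have determinant $\pm2$. So $\Delta\ge6$ and the average is less than $221$.
\item
If $l=23$, then $\Delta\ge2$ and the average is less than $124$.
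\item
For any other $l$, the signature of $T$ prevents it from being unimodular. So
$\Delta\ge4$ and the average is less than $252$.
\end{itemize}
We may therefore choose $\Lambda'$ with at most $252$ roots.

Let $h$ be the Coxeter number of the component of the root system of $\Lambda$ that
contains $\delta$. Exactly $4h-6$ roots of $\Lambda$ are not orthogonal to $\delta$.
If $h>30$, then this component is $D_j$ with $j\ge17$, as $\Lambda$ has rank at
most~$26$. But then $\Lambda'$ would contain the $420$ roots of $D_{15}$. So $h\le30$,
and $\Lambda$ has at most $252+114=366$ roots.
\end{proof}

\end{document}
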